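\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\oc}{\mathcal{O}}
\newcommand{\ec}{\mathcal{E}}
\newcommand{\hc}{\mathcal{H}}
\newcommand{\vc}{\mathcal{V}}
\newcommand{\Eff}{\overline{\mathrm{Eff}}}
\newcommand{\Nef}{\mathrm{Nef}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Semialgebraic cones and pseudoeffective surfaces]
{Semialgebraic cones and pseudoeffective surfaces on a smooth
projective variety with Picard number one}
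\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For a smooth complex projective variety $Y$, let $\Eff_2(Y)$ be the
closed convex cone spanned by the numerical classes of the surfaces
in $Y$. Let $K\subset\bR^{\rho}$ be a closed convex cone, with
nonempty interior and containing no line, which is semialgebraic over
$\bQ$. We prove that there is a simply connected smooth projective
variety $Y$, with $\Pic(Y)\simeq\bZ$, such that a rational linear
isomorphism takes $\Eff_2(Y)$ onto $K$. The same holds for the cone of
nef classes of codimension two. For the proof we show that a compact
section of $K$ is a finite union of images of a Grassmannian under
Hermitian forms. This realizes $K$ as a projection of the cone of
surfaces of a disjoint union $X$ of abelian varieties. We then
construct a complete intersection $Y$ containing $X$ whose cone of
surfaces is exactly this projection. As consequences, every real
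algebraic number is the slope of an extremal ray, the extremal rays
may be parametrized by an essentially arbitrary compact semialgebraic
set over $\bQ$, and every cone of nonnegative polynomials is a nef
cone.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth complex projective variety, and let $N_k(Y)$ be
the real vector space of its $k$-cycles modulo numerical equivalence.
The {\it pseudoeffective cone} $\Eff_k(Y)\subset N_k(Y)$ is the closed
convex cone spanned by the subvarieties of dimension $k$, and the {\it
nef cone} $\Nef^k(Y)$ is its dual. Both are {\it proper} cones: they
are closed and convex, have nonempty interior, and contain no line
(see \cite{FL}). A basic problem is to decide which proper cones arise
in this way.

When $k=1$ one has the theorem of Campana and Peternell \cite{CP}, by
which the boundary of the nef cone lies on countably many algebraic
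hypersurfaces, and the round cones of abelian surfaces are a classical
source of irrational behaviour (see \cite{Cutkosky}). In the range
$2\leq k\leq \dim Y-2$ our knowledge of the possible shapes comes from
examples. The cones are rational polyhedral for spherical varieties
\cite{Li}, for projective bundles over a curve \cite{Fulger}, and for
certain blow-ups of projective space \cite{CLO}. Debarre, Ein,
Lazarsfeld and Voisin \cite{DELV} computed them for some abelian
varieties. In particular they proved that, on a power of an elliptic
curve with complex multiplication, the pseudoeffective classes are
those of the constant strongly positive forms. This gives
semialgebraic cones which are not polyhedral, and nef classes which
are not pseudoeffective. Ottem \cite{Ottem} found classes of the
latter kind also on a fourfold with Picard number one. To our
knowledge, no method was available for prescribing a curved cone of
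cycles in this range.

Here we solve the problem for $k=2$ and for all {\it
$\bQ$-semialgebraic} cones, i.e.\ those defined by a finite Boolean
combination of polynomial inequalities with rational coefficients. (By
the Tarski-Seidenberg Theorem, real algebraic coefficients give the
same class of sets.) The answer is that there is no restriction at
all: {\it every proper $\bQ$-semialgebraic cone is the cone of
surfaces of a smooth projective variety with Picard number one}.

We obtain this from two independent results. To state them, let $X$ be
a smooth projective variety of pure dimension $n\geq 2$, possibly
disconnected. Let $H$ be an ample divisor on $X$, and let
$\gamma=(\gamma_1,\dots,\gamma_s)$, $s\geq 1$, be classes in
$H^4(X;\bQ)$. We denote by
$$
\Delta(X,H,\gamma)\subset\bR^s
$$
the closed convex hull of the points
\begin{equation}\label{point}
\left(\frac{\gamma_1\cdot S}{H^2\cdot S},\dots,
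\frac{\gamma_s\cdot S}{H^2\cdot S}\right),
\end{equation}
where $S$ runs over the integral surfaces in $X$. We say that a class
in $H^4(X;\bQ)$ is a {\it sum of squares} if it has the form
$L_1^2+\dots+L_t^2$, for some $\bQ$-divisors $L_j$. The first result
is the following.

\begin{theorem}\label{abelian}
Let $\Delta\subset\bR^s$ be a compact convex $\bQ$-semialgebraic set
containing the origin in its interior. Then there exist an integer
$n\geq 2$, a disjoint union $X$ of finitely many copies of the abelian
variety $(\bC/\bZ[i])^n$, a very ample divisor $H$ on $X$, and sums of
squares $\gamma_1,\dots,\gamma_s\in H^4(X;\bQ)$, such that
$\Delta(X,H,\gamma)=\Delta$.
\end{theorem}

Thus the cone over $\Delta$ is a linear projection of $\Eff_2(X)$. The
second result says that such a projection can be carried out
geometrically, by embedding $X$ in a larger variety.

\begin{theorem}\label{embedding}
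Let $X$ be a smooth projective variety of pure dimension $n\geq 2$,
possibly disconnected, $H$ a very ample divisor on $X$, and
$\gamma_1,\dots,\gamma_s\in H^4(X;\bQ)$ sums of squares. Assume that
the origin is an interior point of $\Delta(X,H,\gamma)$. Then for any
integer $n'\geq\max\{2n,5\}$ there is a connected, simply connected,
smooth projective variety $Y\supset X$ of dimension $n'$ such that:

{\rm (i)} $\Pic(Y)\simeq\bZ$, and its ample generator $H_Y$ restricts
to $H$;

{\rm (ii)} the $\gamma_i$ extend to algebraic classes $\Gamma_i$ on
$Y$, and $H_Y^2,\Gamma_1,\dots,\Gamma_s$ is a basis of $H^4(Y;\bQ)$;

{\rm (iii)} $\Delta(Y,H_Y,\Gamma)=\Delta(X,H,\gamma)$.
\end{theorem}

Together, the two theorems yield our main result.

\begin{corollary}\label{main}
Let $K\subset\bR^{\rho}$, $\rho\geq 1$, be a proper
$\bQ$-semialgebraic cone. In every sufficiently large dimension there
exist a simply connected smooth projective variety $Y$, with
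$\Pic(Y)\simeq\bZ$ and $b_4(Y)=\rho$, and an isomorphism
$N_2(Y)\simeq\bR^{\rho}$ defined over $\bQ$, which takes $\Eff_2(Y)$
onto $K$. The same statement holds with $N_2(Y)$ and $\Eff_2(Y)$
replaced by $N_2(Y)^*$ and $\Nef^2(Y)$.
\end{corollary}

Some arithmetic hypothesis on $K$ is unavoidable. Indeed, complex
projective varieties fall into countably many isomorphism classes of
abstract schemes, so only countably many cones occur (compare
\cite{KLM}). On the other hand, the dimension of our $Y$ depends on
$K$, and we make no claim about cones of curves or of divisors, nor
about cones which are not semialgebraic.

Let us describe the proof of Theorem \ref{abelian}. By the argument of
\cite{DELV}, on $(\bC/\bZ[i])^n$ the set $\Delta(X,H,\gamma)$ is the
convex hull of the image of the Grassmannian $G$ of planes in $\bC^n$
under $s$ Hermitian forms in the Pl\"ucker coordinates. Hence we have
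to cover $\Delta$ by such images. It is easy to map a suitable subset
of $G$ onto $\Delta$. The difficulty is to keep the rest of $G$ inside
$\Delta$. One would like to push it inwards by means of a nonnegative
function vanishing on that subset. But such a function vanishes to
second order, so it can absorb only errors of second order, and the
errors of first order must be removed beforehand. This is the
principle of the smooth exact penalty functions of nonlinear
programming (see \cite{Fletcher}). We apply it twice. First we
parametrize $\Delta$ by a polynomial map on an open set (Lemma
\ref{polynomial}). Then we imitate polynomials of any degree by
Hermitian forms on $G$, up to second order (Lemma \ref{hermitian}).
Here it is essential to work with planes: one of the two vectors
spanning the plane carries the monomials, and the other one carries
the coefficients of the correction.

In Theorem \ref{embedding}, the variety $Y$ is a general complete
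intersection containing $X$, in the manner of Kleiman and Altman
\cite{KA}, inside a projective model of the classifying space of
$\bC^*\times SL_r^s$. Without the base locus $X$, this is the
Godeaux-Serre construction, as extended to reductive groups by Ekedahl
\cite{Ekedahl}. The classes $\Gamma_i$ are multiples of the second
Chern classes of the universal bundles, and the Lefschetz Theorem
gives (i) and (ii). The main point is (iii), which requires control of
all the surfaces in $Y$. We make the universal bundles depend on a
large integer $k$, so that their second Chern classes have order $k^2$
on $X$, while their twists by $H_Y$ are globally generated off $X$.
The Hodge Index Theorem then shows that on a surface not contained in
$X$ these classes have order at most $k$, relative to the degree
(Lemma \ref{chern}). So all such surfaces lie in the interior of the
cone spanned by the surfaces of $X$.

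We single out three special cases of Corollary \ref{main}. In each of
them $Y$ is a simply connected smooth projective variety with
$\Pic(Y)=\bZ H_Y$, and $H_Y$ is ample.

\begin{corollary}\label{slopes}
For any real algebraic numbers $\theta_1<\theta_2$ there exist $Y$
with $b_4(Y)=2$, and an algebraic class $\Gamma\in H^4(Y;\bQ)$, such
that the infimum and the supremum of $(\Gamma\cdot S)/(H_Y^2\cdot S)$,
over the integral surfaces $S\subset Y$, are $\theta_1$ and
$\theta_2$.
\end{corollary}

\begin{corollary}\label{rays}
Let $M\subset\bR^m$ be a compact $\bQ$-semialgebraic set, contained in
no hyperplane and in no sphere. Then there exists $Y$ with
$b_4(Y)=m+2$ such that the space of the extremal rays of $\Eff_2(Y)$
is homeomorphic to $M$, the rational rays corresponding to the points
of $M\cap\bQ^m$.
\end{corollary}

\begin{corollary}\label{forms}
For any $m,d\geq 1$ there exists $Y$ such that $\Nef^2(Y)$ is
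isomorphic over $\bQ$ to the cone of nonnegative real forms of degree
$2d$ in $m$ variables. In particular there exists $Y$ with $b_4(Y)=28$
such that $\Nef^2(Y)$ is not a linear projection of a set defined by a
linear matrix inequality.
\end{corollary}

Theorem \ref{abelian} is proved in Section 2. Theorem \ref{embedding}
and the corollaries are proved in Section 3.

\section{Proof of Theorem \ref{abelian}}

Choose $\delta>0$ such that $\Delta$ contains the closed ball of
radius $\delta$ centered at the origin. We will use the convexity of
$\Delta$ in the following form:
\begin{equation}\label{convex}
\text{if $p\in\Delta$, $0\leq t\leq 1$ and $|v|\leq t\delta$, then
$(1-t)p+v\in\Delta$.}
\end{equation}
We begin by parametrizing $\Delta$.

\begin{lemma}\label{polynomial}
There exist a polynomial map $\varphi:\bR^m\to\bR^s$ with rational
coefficients, a compact set $M\subset\bR^m$, and a bounded open set
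$\Omega\supset M$, such that $\varphi(M)=\varphi(\Omega)=\Delta$.
\end{lemma}

\begin{proof}
First we construct a smooth affine $\bQ$-scheme $T$, not necessarily
connected or of pure dimension, and a morphism $\pi:T\to\bA^s_{\bQ}$,
such that $T(\bR)$ is compact and $\pi(T(\bR))=\Delta$.

Over any real closed field, a closed semialgebraic set is a finite
union of sets of the form $\{g_1\geq 0,\dots,g_l\geq 0\}$ (\cite{BCR},
Theorem 2.7.2). We apply this to $\Delta$ over the field of real
algebraic numbers. By the Tarski-Seidenberg Theorem the resulting
description also holds over $\bR$. We may write $g_j=g_j(x,\theta)$,
where $\theta$ is a real algebraic number and $g_j(x,z)$ has rational
coefficients. Let $\chi$ be the minimal polynomial of $\theta$, and
let $[\theta_-,\theta_+]$ be an interval with rational endpoints in
which $\theta$ is the only root of $\chi$. The equations
$$
\chi(z)=0,\qquad (z-\theta_-)(\theta_+-z)=z_0^2,\qquad
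g_j(x,z)=z_j^2\quad(1\leq j\leq l)
$$
define an affine $\bQ$-scheme whose real locus is compact and projects
onto $\{g_1\geq0,\dots,g_l\geq 0\}$. Let $T_0$ be the disjoint union
of these schemes.

There exist a smooth quasi-projective $\bQ$-scheme $T_1$ and a
projective morphism $T_1\to T_0$ which is surjective on real points.
In fact, a resolution of singularities of $(T_0)_{red}$ is an
isomorphism over a dense open set, and one treats the complement of
this set by induction on the dimension. The set $T_1(\bR)$ is compact.
Let $\overline T_1$ be a projective closure of $T_1$, and let $h_j$ be
rational forms of the same positive degree, whose common zeros on
$\overline T_1$ are the points of $\overline T_1\setminus T_1$. Then
$T=\overline T_1\setminus\{\sum h_j^2=0\}$ is an affine open subscheme
of $T_1$ with the same real points. It has the required properties.

Embed $T$ in $\bA^m_{\bQ}$, with ideal
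$I=(f_1,\dots,f_c)\subset\bQ[x]$. Put $M=T(\bR)$ and
$f=(f_1,\dots,f_c)$, and extend $\pi$ to a polynomial map on
$\bA^m_{\bQ}$. As $T$ is smooth and affine, the homomorphism
$\bQ[x]/I^2\to\bQ[x]/I$ has a section. In other words there is a
polynomial map $\nu:\bA^m_{\bQ}\to\bA^m_{\bQ}$ such that
\begin{equation}\label{newton}
\nu(x)\equiv x \pmod I,\qquad f_j\circ\nu\in I^2\quad\text{for all $j$.}
\end{equation}
Near each point of $M$, some of the $f_j$ are part of a system of
local coordinates and define $M$. Hence $\dist(x,M)=O(|f(x)|)$ on
every bounded subset of $\bR^m$. Fix a bounded open set
$\Omega_0\supset M$. Since $\pi$ is Lipschitz on bounded sets,
(\ref{newton}) gives a constant $C_0>0$ such that
$$
\dist(\pi(\nu(x)),\Delta)\leq C_0|f(x)|^2\quad\text{for all $x\in\Omega_0$.}
$$
Choose a rational number $\kappa\geq C_0/\delta$, and set
$$
\varphi=(1-\kappa|f|^2)\cdot(\pi\circ\nu),\qquad
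\Omega=\{x\in\Omega_0:\ \kappa|f(x)|^2<1\}.
$$
We have $\varphi=\pi$ on $M$. Moreover (\ref{convex}), with
$t=\kappa|f(x)|^2$, shows that $\varphi(\Omega)\subset\Delta$.
\end{proof}

Give $\bC^n$ and $\bigwedge^2\bC^n$ their standard Hermitian norms.
Let $G$ be the Grassmannian of the two-dimensional subspaces of
$\bC^n$. We represent its points by nonzero decomposable vectors
$\xi\in\bigwedge^2\bC^n$. By a {\it Hermitian function} on $G$ we mean
a function of the form $h(\xi)/|\xi|^2$, where $h$ is a Hermitian form
on $\bigwedge^2\bC^n$ with coefficients in $\bQ(i)$. The Hermitian
functions form a $\bQ$-vector space containing the constant $1$.

In the next lemma $\alpha$ and $\beta$ denote words in the letters
$1,\dots,a$. We write $|\alpha|$ for the length of $\alpha$, $\alpha
j$ for the word $\alpha$ followed by the letter $j$, and $0$ for the
empty word. For $y\in\bC^a$ and $\alpha=j_1\cdots j_l$ we put
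$y^{\alpha}=y_{j_1}\cdots y_{j_l}$. We denote by $\bS$ the unit sphere
of $\bR^a$.

\begin{lemma}\label{hermitian}
Fix integers $a,d\geq 2$. Then for some $n$ there exist a map
$\tau:G\to\bS$ (not necessarily continuous), Hermitian functions $q$
and $F_{\alpha}$, $1\leq|\alpha|\leq d$, and a constant $C$, such
that:

{\rm (a)} $0\leq q\leq 1$, and $\tau$ maps the zero set of $q$ onto
$\bS$;

{\rm (b)} $|F_{\alpha}(\xi)-\tau(\xi)^{\alpha}|\leq Cq(\xi)$ for all
$\xi\in G$ and all $\alpha$.
\end{lemma}

\begin{proof}
{\it Step 1: an algebraic identity.} Consider variables $t_{\alpha}$,
$1\leq|\alpha|\leq d$, and put $t_0=1$. Denote by $r_1,\dots,r_c$ the
polynomials
$$
t_{\alpha j}-t_{\alpha}t_j\quad(1\leq|\alpha|\leq d-1,\ 1\leq j\leq a),
\qquad t_1^2+\dots+t_a^2-1,
$$
and by $J\subset\bQ[t]$ the ideal they generate. Put
$$
\nu(t)=\sum_{0\leq|\alpha|\leq d}t_{\alpha}^2,\qquad
\sigma_j=\tfrac12\,t_j\,(3-t_1^2-\dots-t_a^2)\quad(1\leq j\leq a).
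$$
Modulo $J$ we have $\nu\equiv d+1$ and $\sigma^{\alpha}\equiv
t_{\alpha}$. Moreover every polynomial is congruent modulo $J$ to a
polynomial in $t_1,\dots,t_a$. Therefore there exist
$\lambda_{\alpha l}\in\bQ[t_1,\dots,t_a]$ such that
\begin{equation}\label{identity}
(d+1)t_{\alpha}-\sum_{l=1}^c\lambda_{\alpha l}\,r_l
\equiv\nu\,\sigma^{\alpha}\pmod{J^2}.
\end{equation}
Fix an integer $e\geq d$ which bounds the degrees of all the
$\lambda_{\alpha l}$.

\smallskip
{\it Step 2: coordinates on $G$.} Let $V_d$ be the complex vector
space with coordinates indexed by the words of length $\leq d$. For
$y\in\bC^a$ put $v_d(y)=(y^{\alpha})_{|\alpha|\leq d}\in V_d$. Define
$V_e$ and $v_e$ in the same way. Observe that
\begin{equation}\label{norms}
|v_d(y)|^2=d+1\quad\text{and}\quad |v_e(y)|^2=e+1\quad\text{for $y\in\bS$.}
\end{equation}
We take $\bC^n=V_d\oplus V_e$. We write $\xi=\xi'+Z+\xi''$ according
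to the orthogonal decomposition
$$
\textstyle\bigwedge^2\bC^n=\bigwedge^2V_d\,\oplus\,(V_d\otimes V_e)\,\oplus\,\bigwedge^2V_e,
$$
and we regard $Z$ as a matrix $(Z_{\alpha,\beta})$. Let
$\Sigma\subset G$ be the compact set of the planes $v_d(y)\wedge
v_e(y)$, with $y\in\bS$.

A plane with $Z_{0,0}\neq 0$ has a unique representative
$\xi=(u+w')\wedge(u'+w)$ with $u,u'\in V_d$, $w,w'\in V_e$,
$u_0=w_0=1$ and $u'_0=w'_0=0$. Then
\begin{equation}\label{chart}
\xi'=u\wedge u',\qquad Z=u\otimes w-u'\otimes w',\qquad \xi''=w'\wedge w.
\end{equation}
Put $z=(u_1,\dots,u_a)\in\bC^a$ and $y=\re z$. In this chart, fix a
compact neighborhood $\vc$ of $\Sigma$ on which $y\neq0$. On $\vc$ we
define
$$
\tau=y/|y|,\qquad
\eta=|u-v_d(\tau)|+|w-v_e(\tau)|+|u'|+|w'|.
$$
Outside $\vc$ we let $\tau$ be any constant. Note that
$\tau(\Sigma)=\bS$. All the estimates below are uniform on $\vc$,
where $|\xi|$ is bounded and $\geq1$.

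We extend a quadratic form $A$ with rational coefficients to a
Hermitian form, by the rule $A(u)=A(\re u)+A(\im u)$. If $A$ and $B$
are such forms on $V_d$ and on $V_e$, their tensor product is a
Hermitian form on $V_d\otimes V_e$. So we may define the Hermitian
function
$$
[A,B](\xi)=(A\otimes B)(Z)/|\xi|^2.
$$
By (\ref{chart}), on $\vc$ we have
\begin{equation}\label{product}
[A,B](\xi)=\frac{A(u)}{|u|^2}\cdot\frac{B(w)}{|w|^2}+O(\eta^2).
\end{equation}

\smallskip
{\it Step 3: the functions $F_{\alpha}$.} Let $R_l$ be the quadratic
form on $V_d$ obtained by homogenizing $r_l$. Let $\Lambda_{\alpha l}$
be a rational linear form on $V_e$ such that $\Lambda_{\alpha l}\circ
v_e=\lambda_{\alpha l}$. Define
$$
F_{\alpha}=(d+1)\big[u_0u_{\alpha},\,|w|^2\big]
-(e+1)\sum_{l=1}^c\big[R_l,\,w_0\Lambda_{\alpha l}\big].
$$
For $\xi\in\vc$ put $t_{\alpha}=\re u_{\alpha}$, so that
$(t_1,\dots,t_a)=y$. As $\im u=O(\eta)$, replacing $u$ with $\re u$ in
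(\ref{product}) produces an error $O(\eta^2)$. Hence
$$
F_{\alpha}(\xi)=\frac1{\nu(t)}\left((d+1)t_{\alpha}
-\sum_{l=1}^c r_l(t)\,\frac{(e+1)\Lambda_{\alpha l}(\re w)}{|w|^2}\right)+O(\eta^2).
$$
The $r_l$ vanish at $v_d(\tau)$, so $r_l(t)=O(\eta)$. By (\ref{norms})
and $|y-\tau|\leq\eta$, the factor multiplying $r_l(t)$ equals
$\lambda_{\alpha l}(y)+O(\eta)$. Thus (\ref{identity}) gives
$F_{\alpha}(\xi)=\sigma(y)^{\alpha}+O(\eta^2)$. Finally, we have
$\sigma(y)=\frac12|y|(3-|y|^2)\,\tau$ and $|y|=1+O(\eta)$, whence
$\sigma(y)=\tau+O(\eta^2)$. We obtain
\begin{equation}\label{second}
F_{\alpha}=\tau^{\alpha}+O(\eta^2)\quad\text{on $\vc$.}
\end{equation}

\smallskip
{\it Step 4: the function $q$.} For $1\leq j\leq a$ consider the
Hermitian form
$$
k_j(\xi)=|Z_{j,0}|^2+|Z_{0,j}|^2+|\xi'_{0,j}|^2+|\xi''_{0,j}|^2
-2\re(Z_{j,j}\overline{Z}_{0,0}).
$$
It is nonnegative on decomposable vectors, because of the Pl\"ucker
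relation $Z_{0,0}Z_{j,j}=Z_{j,0}Z_{0,j}+\xi'_{0,j}\xi''_{0,j}$. Define
a Hermitian function $q_1$ by
\begin{align*}
|\xi|^2q_1(\xi)={}&|\xi'|^2+|\xi''|^2
+\sum_{|\beta|<e}\sum_{j=1}^a|Z_{0,\beta j}-Z_{j,\beta}|^2
+\sum_{|\alpha|\leq d}|Z_{\alpha,0}-Z_{0,\alpha}|^2\\
&+\Big|\sum_{j=1}^aZ_{j,j}-Z_{0,0}\Big|^2+\sum_{j=1}^ak_j(\xi).
\end{align*}
Each summand is nonnegative on $G$ and vanishes on $\Sigma$. We claim
that
\begin{equation}\label{growth}
\eta^2=O(q_1)\quad\text{on $\vc$.}
\end{equation}
Put $\vartheta=\sqrt{q_1}$, so that each summand is $O(\vartheta^2)$
on $\vc$. By (\ref{chart}) we have $|u'|\leq|\xi'|$ and
$|w'|\leq|\xi''|$. So $u'$ and $w'$ are $O(\vartheta)$, and
$Z=u\otimes w+O(\vartheta^2)$. In particular
$k_j(\xi)=|u_j-\overline w_j|^2+O(\vartheta^2)$. The remaining
summands now give, in order,
\begin{equation}\label{relations}
\begin{gathered}
w_{\beta j}=z_jw_{\beta}+O(\vartheta),\qquad
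u_{\alpha}=w_{\alpha}+O(\vartheta),\\
\textstyle\sum_jz_jw_j=1+O(\vartheta),\qquad
z_j=\overline w_j+O(\vartheta).
\end{gathered}
\end{equation}
From the first two relations we get $w=v_e(z)+O(\vartheta)$ and
$u=v_d(z)+O(\vartheta)$. From the last two we then get
$z=y+O(\vartheta)$ and $|y|^2=1+O(\vartheta)$. Hence
$z=\tau+O(\vartheta)$, and (\ref{growth}) follows.

Next we look at the zeros of $q_1$ on the whole of $G$. If
$q_1(\xi)=0$ then $\xi'=\xi''=0$, so $\xi=u\wedge w$ for some nonzero
$u\in V_d$ and $w\in V_e$. Suppose $u_0\neq0$, say $u_0=1$. Then the
equations $Z_{0,\beta j}=Z_{j,\beta}$ give $w=w_0v_e(z)$, and we may
assume $w_0=1$. The relations (\ref{relations}) hold without error
terms, and so $\xi\in\Sigma$. Suppose instead $u_0=0$. Then the
equations $Z_{\alpha,0}=Z_{0,\alpha}$ force $w_0=0$. It follows that
the Hermitian function
$$
q_2=\big[\,|u|^2-(d+1)u_0^2,\ |w|^2-(e+1)w_0^2\,\big]
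$$
takes the value $1$ at every zero of $q_1$ outside $\Sigma$. On the
other hand $q_2=O(\eta^2)$ on $\vc$, by (\ref{norms}) and
(\ref{product}).

Let $\kappa$ be a large integer. By (\ref{growth}) we have $\kappa
q_1+q_2\geq q_1$ on $\vc$. The closure of $G\setminus\vc$ is compact
and disjoint from $\Sigma$, so $\kappa q_1+q_2$ is bounded from below
on it by a positive constant. We let $q$ be a positive rational
multiple of $\kappa q_1+q_2$ such that $q\leq1$. Its zero set is
$\Sigma$, which proves (a). Property (b) follows on $\vc$ from
(\ref{second}) and (\ref{growth}). Outside $\vc$ it holds because
$F_{\alpha}-\tau^{\alpha}$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian}]
Take $\varphi$, $M$ and $\Omega$ as in Lemma \ref{polynomial}, and
apply Lemma \ref{hermitian} with $a=m+1$ and
$d=\max\{2,\deg\varphi\}$. We first construct finitely many maps
$\Phi:G\to\bR^s$, whose components are Hermitian functions, such that
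\begin{equation}\label{union}
\Delta=\bigcup_{\Phi}\Phi(G).
\end{equation}

For $c\in\Omega\cap\bQ^m$ and for a rational number
$0<\epsilon\leq1$, consider the polynomial map
$$
P(y)=\varphi\big(c+\epsilon\,(y_1,\dots,y_m)\big)
=\varphi(c)+\sum_{1\leq|\alpha|\leq d}p_{\alpha}y^{\alpha},
\qquad y\in\bR^{m+1}.
$$
By Taylor's formula we may take $p_{\alpha}\in\bQ^s$ with
$\sum|p_{\alpha}|\leq C_1\epsilon$, where $C_1$ does not depend on $c$
and $\epsilon$. Notice that $P(\bS)$ is the image under $\varphi$ of
the closed ball of center $c$ and radius $\epsil$. Fix $\epsilon$ so
small that $(1+C)C_1\epsilon\leq\delta$, and that $\Omega$ contains
all the points at distance $\leq2\epsilon$ from $M$. Cover $M$ by
finitely many closed balls of radius $\epsilon$, which have rational
center and meet $M$. For each of these centers $c$ we have
$P(\bS)\subset\Delta$, and the sets $P(\bS)$ cover $\Delta$. Now put
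$$
\Phi=(1-q)\,\varphi(c)+\sum_{\alpha}p_{\alpha}F_{\alpha}.
$$
The components of $\Phi$ are Hermitian functions, and
$\Phi=(1-q)P(\tau)+v$, where
$$
v=q\sum_{\alpha}p_{\alpha}\tau^{\alpha}
+\sum_{\alpha}p_{\alpha}(F_{\alpha}-\tau^{\alpha}).
$$
By Lemma \ref{hermitian} (b) we have $|v|\leq(1+C)C_1\epsilon q\leq
q\delta$. Hence $\Phi(G)\subset\Delta$ by (\ref{convex}). On the zero
set of $q$ we have $\Phi=P(\tau)$, so $\Phi(G)\supset P(\bS)$ by Lemma
\ref{hermitian} (a). This proves (\ref{union}).

We now pass to the abelian variety $A=\bC^n/\bZ[i]^n$, arguing as in
\cite{DELV}. For a linear form $\ell$ on $\bC^n$ with coefficients in
$\bQ(i)$, the form $\omega_{\ell}=\frac i2\,d\ell\wedge
d\overline{\ell}$ represents the class of a $\bQ$-divisor on $A$. Let
$\omega$ be the sum of the $\omega_{\ell}$ over the $n$ coordinate
functions. Then $\omega$ is the product principal polarization, and
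$3\omega$ represents a very ample divisor $H$. Restricting to a plane
$\xi\in G$, we find
\begin{equation}\label{restrict}
2\,\omega_{\ell}\wedge\omega_{\ell'}\big|_{\xi}
=\frac{|(\ell\wedge\ell')(\xi)|^2}{|\xi|^2}\ \omega^2\big|_{\xi}.
\end{equation}
By polarization in $\ell$ and in $\ell'$, the $\bQ(i)$-span of the
forms $|\ell\wedge\ell'|^2$ contains all the products
$(\ell_1\wedge\ell_1')\,\overline{(\ell_2\wedge\ell_2')}$. Taking real
parts, we see that every Hermitian form on $\bigwedge^2\bC^n$ with
coefficients in $\bQ(i)$ can be written as
$h=\sum_jc_j|\ell_j\wedge\ell_j'|^2$, with $c_j\in\bQ$. Since
$\omega_{\ell}^2=0$, we have
$$
\gamma_h:=\sum_j\big(3\omega_{\ell_j}+3c_j\omega_{\ell'_j}\big)^2
=9\sum_j2c_j\,\omega_{\ell_j}\wedge\omega_{\ell_j'}.
$$
So the class of $\gamma_h$ is a sum of squares, whatever the signs of
the $c_j$. By (\ref{restrict}), the restriction of $\gamma_h$ to $\xi$
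is $h(\xi)/|\xi|^2$ times the restriction of $(3\omega)^2$.

Apply this to the components of one of the maps $\Phi$. We get sums of
squares $\gamma_1,\dots,\gamma_s$ on $A$ such that, for any integral
surface $S\subset A$, the point (\ref{point}) is
$$
\Big(\int_{S_{reg}}\omega^2\Big)^{-1}\int_{S_{reg}}\Phi(T_xS)\,\omega^2.
$$
This is an average of points of $\Delta$, so it lies in $\Delta$. A
plane $\xi$ defined over $\bQ(i)$ is the tangent plane of an abelian
surface $S\subset A$, and for this surface the point (\ref{point}) is
$\Phi(\xi)$. Such planes are dense in $G$. Therefore
$\Phi(G)\subset\Delta(A,H,\gamma)\subset\Delta$.

Finally let $X$ be the disjoint union of one copy of $A$ for each
$\Phi$, with the classes just defined. By (\ref{union}) we have
$\Delta(X,H,\gamma)=\Delta$.
\end{proof}

\section{Proof of Theorem \ref{embedding} and consequences}

We will control the surfaces not contained in $X$ by the following
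estimate. What matters is that it is linear, and not quadratic, in
$D$.

\begin{lemma}\label{chern}
Let $S$ be a smooth connected projective surface, $H$ a nef divisor
with $H^2>0$, and $E$ a vector bundle of rank $r\geq2$ with trivial
determinant. Assume that $E(H)$ is generated by global sections at the
generic point, and that $E(DH)$ is globally generated for some integer
$D\geq1$. Then
$$
|c_2(E)|\leq(rD+r^4)\,H^2.
$$
\end{lemma}

\begin{proof}
We first show that a globally generated coherent torsion sheaf $Q$ on
$S$ satisfies
\begin{equation}\label{torsion}
\ch_2(Q)\geq-\frac{(c_1(Q)\cdot H)^2}{2H^2}.
\end{equation}
Adding generating sections one at a time, we filter $Q$ with quotients
$\oc_S/I_j$, where $I_j\neq0$. Write $I_j=J_j\otimes\oc_S(-C_j)$,
where $C_j$ is an effective divisor, possibly zero, and $J_j$ is an
ideal of finite colength $l_j$. Then $c_1(\oc_S/I_j)=C_j$, and the
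Hodge Index Theorem gives
$$
\ch_2(\oc_S/I_j)=l_j-\frac{C_j^2}2\geq-\frac{(C_j\cdot H)^2}{2H^2}.
$$
The numbers $C_j\cdot H$ are nonnegative, with sum $c_1(Q)\cdot H$.
Summing over $j$ we obtain (\ref{torsion}).

By hypothesis there is an injective map $\psi:\oc_S^r\to E(H)$. Let
$Q$ be the cokernel of its twist $\oc_S((D-1)H)^r\to E(DH)$. This is a
globally generated torsion sheaf. Since $\ch_2(E)=-c_2(E)$, we have
$$
c_1(Q)=rH,\qquad \ch_2(Q)=-c_2(E)+\tfrac12r(2D-1)H^2.
$$
Hence (\ref{torsion}) gives
$c_2(E)\leq\big(rD+\frac12r(r-1)\big)H^2$.

Next, we have $\bigwedge^{r-1}E\simeq E^*$, so the dual of
$\bigwedge^{r-1}\psi$ is an injective map $E((1-r)H)\to\oc_S^r$. Its
cokernel $Q'$ is again a globally generated torsion sheaf, and
$$
c_1(Q')=r(r-1)H,\qquad \ch_2(Q')=c_2(E)-\tfrac12r(r-1)^2H^2.
$$
Now (\ref{torsion}) gives $c_2(E)\geq-\frac12r(r-1)^3H^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
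Put $\Delta=\Delta(X,H,\gamma)$, and choose $\delta>0$ such that
$[-\delta,\delta]^s\subset\Delta$. Clearing denominators, and adding
zero divisors if necessary, we find positive integers $\mu,t$ and
integral divisors $L_{ij}$ such that
$$
\mu^2\gamma_i=L_{i1}^2+\dots+L_{it}^2\qquad(1\leq i\leq s).
$$
Put $r=2t$. Choose $b\geq1$ such that all the line bundles
$\oc_X(bH\pm L_{ij})$ are globally generated. Then choose a positive
integer $k$ so large that
\begin{equation}\label{choice}
\frac{rkb+r^4}{k^2\mu^2}\leq\delta,
\end{equation}
and put $D=kb$. The vector bundles
$$
E_i=\bigoplus_{j=1}^t\big(\oc_X(kL_{ij})\oplus\oc_X(-kL_{ij})\big)
$$
have rank $r$ and trivial determinant. Each $E_i(DH)$ is globally
generated, and
\begin{equation}\label{ctwo}
c_2(E_i)=-k^2\mu^2\gamma_i.
\end{equation}
Fix an integer $N\geq n'+r$ which is also larger than $h^0(\oc_X(H))$
and than all the $h^0(E_i(DH))$.

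We now construct the ambient variety. Let $W$ be the vector space of
the tuples $(x,A_1,B_1,\dots,A_s,B_s)$, where $x\in\bC^{N+1}$ and the
$A_i$, $B_i$ are $r\times N$ matrices. The group $\bC^*\times SL_r^s$
acts on $W$ by
$$
(\lambda,g_1,\dots,g_s):\quad x\mapsto\lambda x,\quad
A_i\mapsto\lambda g_iA_i,\quad B_i\mapsto\lambda^Dg_iB_i.
$$
Let $W^{\circ}\subset W$ be the open set where $x\neq0$ and each
$r\times 2N$ matrix $(A_i\,|\,B_i)$ has rank $r$. Let
$\mathcal C\subset\bigwedge^r\bC^{2N}$ be the affine cone over the
Grassmannian of $r$-planes. Taking maximal minors, we map $W$ to the
irreducible affine variety $T=\bC^{N+1}\times\mathcal C^s$, on which
$\bC^*$ acts with positive weights. Hence
$$
\overline U=(T\setminus\{0\})/\bC^*=\operatorname{Proj}\bC[T]
$$
is an irreducible projective variety. It contains the open set
$$
U=\big((\bC^{N+1}\setminus\{0\})\times(\mathcal C\setminus\{0\})^s\big)/\bC^*.
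$$
The coordinates $x$ make $U$ a locally trivial bundle over $\bP^N$,
with fibre $(\mathcal C\setminus\{0\})^s$. Thus $U$ is smooth, and
$W^{\circ}\to U$ is a principal bundle with group $\bC^*\times
SL_r^s$.

Associated with it we have a line bundle $\hc$ on $U$, which is the
pull-back of $\oc_{\bP^N}(1)$, and vector bundles $\ec_1,\dots,\ec_s$
of rank $r$ with trivial determinant. The columns of $A_i$ are
sections of $\ec_i\otimes\hc$, and the columns of $B_i$ are sections
of $\ec_i\otimes\hc^D$. Since $\hc$ is globally generated and
$(A_i\,|\,B_i)$ has rank $r$, we see that
\begin{equation}\label{global}
\text{$\ec_i\otimes\hc^D$ is globally generated on $U$.}
\end{equation}
Let $U'\subset U$ be the open set where every $A_i$ has rank $r$. Then
\begin{equation}\label{generic}
\text{$\ec_i\otimes\hc$ is generated by global sections at each point of $U'$.}
\end{equation}
The $r\times N$ matrices of rank $<r$ have codimension $N-r+1$, and
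$\overline U\setminus U$ has codimension $\geq N+1$. Therefore
\begin{equation}\label{codim}
\operatorname{codim}(\overline U\setminus U')\geq N-r+1>n'.
\end{equation}

The complement of $W^{\circ}$ in $W$ has codimension $\geq N+1$, so
$W^{\circ}$ is $2N$-connected. It follows that in degrees $\leq 4$ the
homotopy and the cohomology groups of $U$ are those of the classifying
space of $\bC^*\times SL_r^s$. Thus $U$ is simply connected, and
\begin{equation}\label{cohomology}
H^2(U;\bZ)=\bZ\,c_1(\hc),\qquad
H^4(U;\bZ)=\bZ\,c_1(\hc)^2\oplus\bigoplus_{i=1}^s\bZ\,c_2(\ec_i).
\end{equation}

Next we embed $X$ in $U$. Trivialize each $\det E_i$. For $x$ take
$N+1$ sections spanning $H^0(X,\oc_X(H))$. For the columns of $B_i$
take $N$ sections generating $E_i(DH)$, and take $A_i=0$. In local
trivializations these data give maps to $W^{\circ}$, which differ by
the action of the group. So they define a morphism $X\to U$, under
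which $\hc$ and $\ec_i$ pull back to $\oc_X(H)$ and $E_i$. It is a
closed embedding, because its composition with $U\to\bP^N$ is one.

Embed $\overline U$ in a projective space, and put $u=\dim U$. Choose
$l$ such that the forms of degree $l$ vanishing on $X$ generate the
sheaf $\mathcal I_{X,\overline U}(l)$. We let $Y\subset\overline U$ be
the subscheme defined by $u-n'$ general such forms. The linear system
has no base points outside $X$. Hence (\ref{codim}) implies that
\begin{equation}\label{avoid}
Y\setminus X\subset U',
\end{equation}
and in particular $Y\subset U$. By the Bertini Theorem, $Y\setminus X$
is smooth of pure dimension $n'$. Along $X$, the differentials of the
equations of $Y$ are $u-n'$ general elements of a space of sections
generating the twisted conormal bundle $N^*_{X/U}(l)$, which has rank
$u-n$. The locus where they are dependent is empty or of codimension
$n'-n+1$ in $X$. As $n'\geq2n$, it is empty (compare \cite{KA}). So
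$Y$ is smooth and projective, of pure dimension $n'$.

To compute the topology of $Y$ we use the following form of the
Lefschetz Theorem (\cite{GM}, Part II, Section 1.2). {\it Let $U$ be a
smooth connected locally closed subvariety of dimension $u$ of a
projective space. Let $\Lambda$ be any linear subspace of codimension
$c$, and let $\Lambda_{\epsilon}$ be its $\epsilon$-neighborhood in
the Fubini-Study metric. For small $\epsilon>0$, the map
$\pi_j(U\cap\Lambda_{\epsilon})\to\pi_j(U)$ is bijective if $j<u-c$,
and surjective if $j=u-c$.}

After the Veronese embedding of degree $l$ we have $Y=\overline
U\cap\Lambda$, with $\Lambda$ of codimension $u-n'$. The compact set
$\overline U\setminus U$ does not meet $\Lambda$. So for small
$\epsilon$ the set $U\cap\Lambda_{\epsilon}$ equals $\overline
U\cap\Lambda_{\epsilon}$, and the inclusion of $Y$ in the latter is a
homotopy equivalence (see \cite{Durfee}). We deduce that $Y$ is
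connected and simply connected, and that $H^j(U;\bZ)\to H^j(Y;\bZ)$ is
an isomorphism for $j<n'$, hence for $j\leq4$. Put
$$
H_Y=\hc|_Y,\qquad \Gamma_i=-\frac1{k^2\mu^2}\,c_2(\ec_i)|_Y.
$$
By (\ref{cohomology}) we have $\Pic(Y)=H^2(Y;\bZ)=\bZ H_Y$. Since
$H_Y$ is globally generated, it is the ample generator. This proves
(i), while (ii) follows from (\ref{cohomology}) and (\ref{ctwo}).

It remains to prove (iii). The surfaces contained in $X$ give points
(\ref{point}) whose closed convex hull is $\Delta$. Let $S\subset Y$
be an integral surface not contained in $X$. By (\ref{avoid}) its
generic point lies in $U'$. In view of (\ref{global}) and
(\ref{generic}), we may apply Lemma \ref{chern} to the pull-backs of
$H_Y$ and $\ec_i$ to a desingularization of $S$. Taking (\ref{choice})
into account, we get
$$
\frac{|\Gamma_i\cdot S|}{H_Y^2\cdot S}\leq\frac{rD+r^4}{k^2\mu^2}\leq\delta
\qquad(1\leq i\leq s).
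$$
So the point attached to $S$ lies in
$[-\delta,\delta]^s\subset\Delta$, and $\Delta(Y,H_Y,\Gamma)=\Delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main}]
For $\rho=1$ take a projective space. Assume $\rho=s+1\geq2$. Since
$K$ is proper, there exist a rational linear form $x_0$ which is
positive on $K\setminus\{0\}$, and a rational interior point $p$ of
$K$ with $x_0(p)=1$. Complete $x_0$ to a system of rational linear
coordinates $x_0,\dots,x_s$ in which $p=(1,0,\dots,0)$. Then $K$ is
the cone over $\{1\}\times\Delta$, where $\Delta\subset\bR^s$
satisfies the hypotheses of Theorem \ref{abelian}.

By Theorems \ref{abelian} and \ref{embedding}, in every sufficiently
large dimension we obtain $Y$ with $\Delta(Y,H_Y,\Gamma)=\Delta$.
Consider the linear map
$$
N_2(Y)\to\bR^{s+1},\qquad
\zeta\mapsto(H_Y^2\cdot\zeta,\ \Gamma_1\cdot\zeta,\dots,\Gamma_s\cdot\zeta).
$$
It is defined over $\bQ$. It is injective, because the class of any
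cycle of codimension two is a combination of $H_Y^2$ and the
$\Gamma_i$. It takes $\Eff_2(Y)$ onto the cone over
$\{1\}\times\Delta$, that is, onto $K$. As $K$ has nonempty interior,
the map is an isomorphism.

The dual cone $K^*$ is proper, and it is $\bQ$-semialgebraic by the
Tarski-Seidenberg Theorem. If we realize $K^*$ as $\Eff_2(Y)$, then
$\Nef^2(Y)\simeq K^{**}=K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{slopes}]
Choose a rational number $c$ with $\theta_1<c<\theta_2$. Apply
Theorems \ref{abelian} and \ref{embedding} to
$\Delta=[\theta_1-c,\theta_2-c]$, and put $\Gamma=\Gamma_1+cH_Y^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rays}]
Let $M'\subset\bR^{m+1}$ be the image of $M$ under the embedding
$x\mapsto(x,|x|^2)$, and let $\Delta$ be the convex hull of $M'$. It
is compact and $\bQ$-semialgebraic, by the theorems of Carath\'eodory
and Tarski-Seidenberg. The hypothesis on $M$ means that $M'$ lies in
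no affine hyperplane, so $\Delta$ has nonempty interior. Every extreme
point of $\Delta$ belongs to $M'$. Conversely, for $p\in M$ the
function $|x-p|^2$ is affine in $(x,|x|^2)$, is nonnegative on $M'$,
and vanishes there only at $(p,|p|^2)$. So the set of the extreme
points of $\Delta$ is $M'$. It now suffices to apply Corollary
\ref{main} to the cone over $\{1\}\times\Delta$, and to note that the
ray through $(1,x,|x|^2)$ is rational if and only if $x\in\bQ^m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{forms}]
The cone of nonnegative forms is proper, and it is
$\bQ$-semialgebraic by the Tarski-Seidenberg Theorem. So the first
assertion follows from Corollary \ref{main}. For the second one take
the cone of nonnegative ternary sextics, which has dimension $28$. By
a theorem of Scheiderer \cite{Scheiderer}, it is not a linear
projection of a set defined by a linear matrix inequality.
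\end{proof}

\end{document}
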